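\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\title[Isometric Embeddings of Closed Space Forms]{%
  Isometric Embeddings of Closed Space Forms\\ in Linear Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
 \newtheorem{theorem}{Theorem}[section]
 \newtheorem{introtheorem}{Theorem}
 \renewcommand{\theintrotheorem}{\Roman{introtheorem}}
 \newtheorem{proposition}[theorem]{Proposition}
 \newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
 \newtheorem{definition}[theorem]{Definition}
 \newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\left\langle{#1},{#2}\right\rangle}
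\newcommand{\claim}[2]{\par\medskip\noindent{\bf Claim #1.}~{\it #2}\par}
\begin{document}
\begin{abstract}
 We prove that every closed $n$-manifold of constant curvature, and in
 particular every closed hyperbolic $n$-manifold, has a smooth isometric
 embedding into the $200n$-dimensional space form of any prescribed
 curvature. The order of growth is optimal. The main tool is a theorem
 which re-embeds a closed $n$-dimensional submanifold isometrically in
 $\R^{d+20n+10}$ whenever it lies locally in affine subspaces of
 dimension $d$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\Sigma^m(c)$ be the complete simply connected $m$-manifold of constant
curvature $c$, and put $\HH^m=\Sigma^m(-1)$. Isometric immersions between
space forms of equal curvature are well understood in low codimension.
Those of $\Sigma^n(c)$ into $\Sigma^{n+1}(c)$ are cylinders for $c=0$
\cite{HN} and are totally geodesic for $c>0$ \cite{OS}. For $c<0$ they form
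a large family, studied by Nomizu \cite{Nomizu} and Ferus \cite{Ferus}, and
described for $n=2$ by Honda \cite{Honda} through curves in the space of
oriented geodesics.

The images of all these immersions contain complete geodesics, and closed
hyperbolic manifolds are absent from that theory. Indeed, if a closed
$n$-manifold of constant curvature $c\le 0$ is isometrically immersed in
$\R^N$ or in $\Sigma^N(c)$, then
\begin{equation}\label{eq:lower}
  N\ge 2n \tag{$*$}
\end{equation}
(Tompkins \cite{Tompkins}, Chern and Kuiper \cite{CK}, Otsuki
\cite{Otsuki}; see also \cite{DT}). It is then natural to ask how large $N$
really has to be.

For $\HH^n$ itself a linear dimension suffices: Blanu\v{s}a \cite{Blanusa}
immersed it in $\R^{6n-5}$ and Henke \cite{Henke} in $\R^{4n-3}$. Their
formulas use global horospherical coordinates and do not descend to compact
quotients. Linear bounds are also known for $C^1$ embeddings \cite{Nash54}
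and for piecewise linear isometric maps \cite{Zalgaller,Krat}. For smooth
embeddings of closed hyperbolic manifolds of large dimension, however, the
best published bounds that we know are those valid for arbitrary metrics
\cite{Nash56,Gromov,Gunther}, and they have the form $n^2/2+O(n)$. (For
$n=2$, immersions of all closed surfaces in $\R^4$ were recently obtained in
\cite{OpenAI}.) In this paper, we determine the order of growth.

\begin{introtheorem}\label{thm:main}
 Let $M$ be a closed $n$-manifold of constant sectional curvature, and let
 $\tilde c\in\R$. Then $M$ has a $C^\infty$ isometric embedding into every
 nonempty open subset of $\Sigma^{200n}(\tilde c)$.
\end{introtheorem}

\noindent
Thus every closed hyperbolic $n$-manifold is a smooth Riemannian submanifold
of $\R^{200n}$ and of $\HH^{200n}$, whatever its volume and fundamental
group. By \eqref{eq:lower}, only the constant can be improved.

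The usual way of patching local embeddings uses about $n$ functions in each
of about $n$ overlapping charts, and so costs $n^2$ dimensions. We count
something else. A map $F:M\to\R^N$ is said to have {\it local rank at most
$d$\/} if every point has a neighborhood whose image lies in a
$d$-dimensional affine subspace. Any number of components may be added at no
cost in local rank, as long as they are locally affine combinations of a few
functions. In Section~\ref{sec:compress}, we show that the local rank
controls the dimension:

\begin{introtheorem}\label{thm:compress}
 Let $M$ be a closed $n$-manifold and $\Psi:M\to\R^{N}$ a $C^\infty$
 embedding of local rank at most $d$. Then the metric induced by $\Psi$ is
 also induced by a $C^\infty$ embedding $M\to\R^{d+20n+10}$.
\end{introtheorem}

\noindent
No assumption is made here on the curvature or on $N$.

In Section~\ref{sec:space}, we write a conformal multiple of the metric of a
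space form as a sum $\sum\pm df_i^2$ in which the functions $f_i$ have local
rank $O(n)$ (Proposition~\ref{prop:space}). In Section~\ref{sec:signs}, we
remove the negative signs (Proposition~\ref{prop:positive}) and deduce
Theorem~\ref{thm:main}.

Several ingredients are classical. The winding of a function around a circle
of variable radius is Nash's twist \cite{Nash54}. The folding of coordinates
along polygonal lines is borrowed from the piecewise linear theory
\cite{Zalgaller,Krat}. The boxes of Section~\ref{sec:compress} are a variant
of Lebesgue's brick covering, and the light cone model and the Clifford torus
are used in the standard way \cite{DT}.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $M$ is a closed $n$-manifold, functions are of class
$C^\infty$ unless otherwise stated, and $df^2$ means $df\otimes df$.

\subsection{Function spaces and relations}

A {\it function space\/} is a finite-dimensional vector space $\A$ of
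functions on $M$, taken modulo constants. We write $\A_x$ for the space of
their germs at $x$, again modulo constants, and call $\max_x\dim\A_x$ the
{\it local rank\/} of $\A$. The local rank of a map is that of the span of
its components.

Let $[f]^2$ denote the square of $f$ in the symmetric power $S^2\A$ or
$S^2\A_x$. An element $G=\sum\lambda_i[f_i]^2$ {\it induces\/} the tensor
$\sum\lambda_i\,df_i^2$. We write $G\ge0$ if $G$ is a sum of squares, and
$G>0$ if it is the sum of the squares of a spanning set. The condition $G>0$
is open.

\begin{definition}[Relations]
 A {\it weight system\/} is a finitely supported function
 $w:\A\to\R$, $f\mapsto w_f$. It {\it represents\/} $\sum w_f[f]^2$. It is a
 {\it relation\/} on an open set $U$ if it has at most four nonzero entries
 and $\sum w_f\,df^2=0$ on $U$. For $G,G'\in S^2\A_x$ we write $G\sim G'$ if
 $G-G'$ is represented by a sum of relations on a neighborhood of $x$.
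\end{definition}

\begin{lemma}\label{lem:relations}
 If two weight systems represent equivalent elements of $S^2\A_x$, then their
 difference is a sum of relations on a neighborhood of $x$.
\end{lemma}

\begin{proof}
We may assume that they represent the same element. Moving weight between two
functions with the same germ is a relation near $x$. So it suffices to show,
for a real vector space $V$, that the weight systems on $V$ representing
$0\in S^2V$ are spanned by those among them with at most four nonzero
entries. Let $q:V\to\R$ be a function annihilating the latter. The symmetric
square of a plane has dimension three, so $q$ is a quadratic form on every
plane. Hence the polarization of $q$ is homogeneous in each variable, and it
is biadditive by the parallelogram law \cite{JN}. Thus $q$ is a quadratic
form on $V$, and it annihilates every system representing $0$.
\end{proof}

\subsection{Bends and switches}

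A {\it bend\/} of a function $y$ is a pair of functions $(v_1,v_2)$ with
$dv_1^2+dv_2^2=dy^2$. For instance, $\gamma(y)$ is a bend for any unit speed
plane curve $\gamma$. If $f$ is smooth on the range of $y$ and $\eta$ is
small, then
\begin{equation}\label{eq:bend}
  \Bigl(\eta f(y),\ \int^y\sqrt{1-\eta^2f'^2}\,\Bigr)
\end{equation}
is a bend. The following observation is immediate, and it holds equally for
germs.

\begin{lemma}\label{lem:bend}
 Let $H>0$ in $S^2\A$, and let $(v_1,v_2)$ be a bend of $y\in\A$. For small
 $\eta>0$, the element $H+\eta([v_1]^2+[v_2]^2-[y]^2)$ is positive for the
 space spanned by $\A$, $v_1$ and $v_2$. It differs from $H$ by a relation.
\end{lemma}

We use three kinds of unit speed plane curves. Each is obtained from a
polygonal line with right angles by spreading the turn at each vertex $p$, in
a fixed smooth monotone way, over the parameter interval $[p,p+\eps]$. The
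curve depends continuously on $\eps\ge0$, and for $\eps=0$ it is the
polygonal line itself. Let $e_1,e_2$ be the standard basis of $\R^2$.
\begin{itemize}
\item The {\it corner\/} $(u,r)$ has one vertex, at $0$. We have $u(y)=y$ and
  $r(y)=0$ for $y\le0$, $\;0<r'\le1$ for $y>0$, and $(u',r')=e_2$ for
  $y\ge\eps$.
\item A {\it staircase\/} has finitely many vertices, and its directions are
  alternately $e_1$ and $e_2$.
\item A {\it square of mesh $\ell$\/} turns left at each point of a set
  $p+\ell\Z$. It is closed, and we center it at the origin, so that it lies
  in the disc of radius $\ell$.
\end{itemize}

Given functions $t$, $\phi$ and a unit speed plane curve $\gamma$, we define
the {\it switch\/} of $(t,\phi)$ along $\gamma$ by d'Alembert's formulas
\[
  E=\tfrac12\bigl(\gamma(t+\phi)+\gamma(t-\phi)\bigr),\qquad
  O=\tfrac12\bigl(\gamma(t+\phi)-\gamma(t-\phi)\bigr),
\]
and we write $E=(E_1,E_2)$ and $O=(O_1,O_2)$.

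\begin{lemma}\label{lem:switch}
 We have $|dE|^2+|dO|^2=dt^2+d\phi^2$ and $|O|\le|\phi|$. Wherever $\gamma$
 is straight on $[t-|\phi|,t+|\phi|]$, we have $E=\gamma(t)$ and
 $O=\phi\,\gamma'(t)$.
\end{lemma}

\begin{proof}
Both sides of the first identity equal
$\frac12\{d(t+\phi)^2+d(t-\phi)^2\}$. The rest is clear.
\end{proof}

\noindent
So a switch hands $\phi$ over from one coordinate to another as $t$ passes a
vertex, and $O$ vanishes wherever $\phi$ does.

\subsection{General position}\label{sec:genpos}

Finitely many closed subsets of $M$ are {\it in general position\/} if, for
each $k\ge1$, the points lying in at least $k$ of them are contained in a
finite union of submanifolds of codimension $k$. Then no point lies in $n+1$
of the sets. By compactness, the same is true of sufficiently small
neighborhoods of them.

Let $f_1,\dots,f_j$ be smooth functions. Apply Sard's theorem to their
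restrictions to $M$ and to the submanifolds just mentioned. It follows that,
for almost every $p$, general position is preserved when we add one closed
set contained in $\bigcup_i\{f_i=p\}$, or in
$\bigcup_i\{f_i\in p+\ell\Z\}$. In particular, finitely many small geodesic
spheres can be put in general position by arbitrarily small changes of their
radii.

\subsection{The light cone model}

Now let $(M,g)$ have constant curvature $c$. The space $\Sigma^n(c)$ is a
hyperplane section of the light cone of $\R^{n+1,1}$, and its isometries
extend linearly. Hence there are a flat vector bundle $\E\to M$ with a
parallel metric of signature $(n+1,1)$, a section $X$, and a parallel section
$P$, such that
\[
  \inner XX=0,\qquad \inner{dX}{dX}=g,\qquad
  \inner XP=-1,\qquad \inner PP=-c .
\]
For $c=-1$, for example, one takes $X=(z,1)$ with
$z\in\HH^n\subset\R^{n,1}$, and $P=(0,-1)$.

All balls in $M$ will be geodesic balls of radius less than a quarter of the
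injectivity radius. Let $X_q$ be the parallel section near $q$ with value
$X(q)$ at $q$. Then $\inner{X_q}{X_{q'}}\le0$ for nearby points $q,q'$. The
function $\nu_q=-\inner X{X_q}$ vanishes at $q$ and is an increasing function
of the distance from $q$.

Given a function $\sigma\ge1$, we put $Y=\sigma X$, so that
$\inner{dY}{dY}=\sigma^2g$. The local functions $\inner YV$, with $V$
parallel, are called {\it linear}. They form a space of dimension at most
$n+2$ near each point. A ball $B=\{\nu_q<a\}$ has the linear defining
function
\begin{equation}\label{eq:ball}
  b=\sigma(a-\nu_q)=-\inner Y{aP-X_q}.
\end{equation}
A function of $b$ which vanishes for $b\le0$ is extended by zero outside $B$.
We call $\{0\le b\le\eps\}$ the {\it shell\/} of $B$. It is contained in
$\{0\le a-\nu_q\le\eps\}$, whatever $\sigma$ is.

\begin{lemma}\label{lem:balls}
 Let $f\ge0$ be continuous on $M$ and let $\eta>0$. If $\rho$ is small
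 enough, then there are $\theta>0$, finitely many points $q$ in the support
 of $f$, and numbers $0<\kappa_q<\eta$, such that
 \[
   \Bigl|\sum\kappa_q\beta_q-f\Bigr|<\eta
 \]
 for all functions $\beta_q:M\to[0,1]$, smooth or not, which equal $1$ on
 $B(q,\rho-\theta)$ and $0$ outside $B(q,\rho+\theta)$. If $f$ is constant,
 $\rho$ can be chosen independently of $\eta$.
\end{lemma}

\begin{proof}
All balls of radius $\rho$ have the same volume $v$. If $\rho$ is small or
$f$ is constant, the mean of $f$ over $B(x,\rho)$ is within $\eta/2$ of
$f(x)$. Divide $M$ into measurable sets $D$ of diameter less than $\theta$,
choose a point $q$ in each, and put $\kappa_q=f(q)\operatorname{vol}(D)/v$,
discarding the zero terms. The difference between $\sum\kappa_q\beta_q(x)$
and that mean is controlled by the modulus of continuity of $f$ and by the
volume of $B(x,\rho+2\theta)\setminus B(x,\rho-2\theta)$. It tends to zero
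with $\theta$, uniformly in $x$, and so does $\max\kappa_q$.
\end{proof}

\section{Compression of Embeddings of Small Local Rank}\label{sec:compress}

In this section, we prove Theorem~\ref{thm:compress} by lowering the ambient
dimension one unit at a time. The number of steps is not bounded in terms of
$n$, and each step creates new vertices. We therefore carry out all the steps
with polygonal lines, keep the vertices in general position, and fix the
rounding parameter $\eps$ only at the very end.

\subsection{Admissible families}

Fix an embedding $\Psi$ of local rank at most $d$, and put
\[
  m=2n+1,\qquad N_*=d+4n+7m+2 .
\]

\begin{definition}[Admissible families]
 An {\it admissible family\/} in $\R^N$ consists of maps $F_\eps:M\to\R^N$
 $(0\le\eps<\eps_0)$, jointly continuous in $\eps$ and the point, and of
 finitely many closed {\it singular sets\/} in general position, with the
 following properties.
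 \begin{enumerate}[({A}1)]
 \item For $\eps>0$, the map $F_\eps$ is smooth and induces the same metric
   as $\Psi$.
 \item The graph of $F_0$ lies in a finite union of graphs of smooth maps on
   $M$, and the first $m$ components of $F_0$ form an injective map.
 \item Let $x$ lie in exactly $k$ singular sets. Then there are a
   neighborhood $U$ of $x$ and a subspace $V\subset\R^N$ of dimension at most
   $d+4k$ such that $dF_\eps(TU)\subset V$ for all small $\eps>0$.
 \end{enumerate}
\end{definition}

\noindent
Condition (A3) says that, on $U$, the differentials of the components of
$F_\eps$ are linear combinations of $d+4k$ one-forms, with constant
coefficients that do not depend on $\eps$. Note that $k\le n$.

\begin{proposition}\label{prop:step}
 If $N>N_*$ and there is an admissible family in $\R^N$, then there is one in
 $\R^{N-1}$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:step}}

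Write
\[
  F_\eps=(t,\phi,F')\in\R^m\times\R^{m+1}\times\R^{N-2m-1},
\]
and mark values at $\eps=0$ by a superscript $0$. We shall cut the $m+1$
components of $\phi$ into pieces with small supports, and add the pieces to
$F'$ in directions normal to it. The cutting doubles the $m$ components of
$t$, so the net gain is one dimension.

Since $M$ is compact and $t^0$ is injective, (A3) gives $\delta>0$ with the
following property. For every closed cube in $\R^m$ of side $2\delta$, there
is a subspace of $\R^{N-2m-1}$ of dimension at most $d+4n$ which contains the
image of $dF'$ on the preimage of the cube under $t^0$, for all small $\eps$.

\subsubsection*{A forest of boxes}
Let $J$ be a compact interval whose interior contains all values of
$t^0_1,\dots,t^0_m$. We build a forest whose nodes of depth $i$ are closed
boxes $I_1\times\dots\times I_i\times J^{m-i}$. There are $2m+2$ roots, each
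a copy of $J^m$, and we process them one after another.

To process a node of depth $i-1<m$, we choose finitely many interior points
of $J$, called its {\it levels\/}; they are said to have {\it direction\/}
$i$. We require that
\begin{itemize}
\item they differ from all levels of direction $i$ chosen before, and
\item they divide $J$ into intervals shorter than $\delta$, and shorter than
  the distance between any two levels of direction $i$ chosen before.
\end{itemize}
These intervals, taken as $I_i$, define the children of the node. We then
process the children, finishing each one before starting the next. The nodes
of depth $m$ are the {\it leaves\/}, and we order them as they are reached.

\claim1{Each leaf meets at most $5m+1$ earlier leaves.}

\begin{proof}
Let $B=I_1\times\dots\times I_m$ be a leaf. Between the choice of $I_i$ and
the moment when $B$ is reached, no level of direction $i$ is chosen. So at
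that moment $I_i$ contains at most three levels of direction $i$, namely its
endpoints and at most one older level.

The nodes existing at that moment which meet $B$ form a forest with $2m+2$
roots. In this forest, a node of depth $i-1$ has at most $1+j$ children,
where $j$ is the number of its own levels in $I_i$. Each level belongs to
only one node. Hence there are at most $2m+2+3m$ terminal nodes, and $B$ is
one of them.
\end{proof}

To each leaf $B$ we attach the subspace $V_B$ belonging to the concentric
cube of side $2\delta$. Since $N-2m-1\ge d+4n+5m+2$, Claim~1 allows us to
choose successively unit vectors $\xi_B\in\R^{N-2m-1}$ such that
\begin{equation}\label{eq:xi}
  \xi_B\perp V_B,\qquad
  \xi_B\perp\xi_{B'}\quad\text{for distinct leaves $B,B'$ which meet}.
\end{equation}

Let $B^+$ be the box $B$ enlarged by $3\theta$ on each side. We fix
$\theta>0$ so small that each $B^+$ lies in the cube defining $V_B$, that
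disjoint leaves have disjoint enlargements, and that the levels of each
direction, together with the endpoints of $J$, are more than $8\theta$ apart.
Below, each level will be moved by less than $\theta$. The boxes $B^+$ and
the vectors $\xi_B$ stay fixed.

\subsubsection*{A function at each node}
Let $\eps<\theta/4$. Choose squares $\zeta_0,\dots,\zeta_m$ of mesh
$\ell<\theta/2$, and assign to the roots the $2m+2$ components of the maps
$\zeta_j(\phi_j)$, where $\phi=(\phi_0,\dots,\phi_m)$. Let $\gamma_i$ be the
staircase whose vertices are all the levels of direction $i$. The {\it
slabs\/} $\{|t_i-p|<\theta\}$ of these levels $p$ are disjoint.

Suppose that a node of depth $i-1$ carries a function $\omega$ with
$|\omega|\le\ell$. We define the functions of its children as follows.
\begin{itemize}
\item Outside the slabs of the levels of this node, the child whose interval
  contains $t_i$ receives $\omega$, and the other children receive $0$.
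\item In the slab of one of its levels $p$, form the switch $(E,O)$ of
  $(t_i,\omega)$ along $\gamma_i$. Each of the two children adjacent to $p$
  receives the component of $O$ in the direction which $\gamma_i$ has on that
  child's side of $p$. The other children receive $0$.
\end{itemize}
Let $E^{(i)}:M\to\R^2$ equal the corresponding $E$ in each slab of direction
$i$, and equal $\gamma_i(t_i)$ outside these slabs. By
Lemma~\ref{lem:switch}, the two prescriptions agree near the boundaries of
the slabs. So the new functions are smooth for $\eps>0$, those of the
children are again bounded by $\ell$, and
\[
  |dE^{(i)}|^2+\sum_{\text{depth }i}d\omega^2
  =dt_i^2+\sum_{\text{depth }i-1}d\omega^2 .
\]
Summing over $i$ and writing $\omega_B$ for the function of a leaf $B$, we
obtain
\begin{equation}\label{eq:split}
  \sum_i|dE^{(i)}|^2+\sum_B d\omega_B^2=|dt|^2+|d\phi|^2 .
\end{equation}
The function of a child vanishes wherever that of its parent does. It also
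vanishes wherever $t_i$ is at distance at least $\theta$ from the child's
(moved) interval. Hence, for small $\eps$,
\begin{equation}\label{eq:support}
  \operatorname{supp}\omega_B\subset(t^0)^{-1}(B^+).
\end{equation}
We now define
\[
  \tilde F_\eps=\Bigl(E^{(1)},\dots,E^{(m)},\ F'+\sum_B\omega_B\,\xi_B\Bigr)
  \in\R^{2m}\times\R^{N-2m-1}=\R^{N-1}.
\]

\claim2{For small $\eps>0$, the maps $\tilde F_\eps$ and $F_\eps$ induce the
same metric.}

\begin{proof}
By \eqref{eq:xi} and \eqref{eq:support}, $\xi_B$ is orthogonal to $dF'$ on
the support of $\omega_B$, and $\xi_B\perp\xi_{B'}$ whenever the supports of
$\omega_B$ and $\omega_{B'}$ meet. So the last block induces
$|dF'|^2+\sum d\omega_B^2$, and \eqref{eq:split} applies.
\end{proof}

\claim3{For a suitable choice of the vertices of the squares and of the moved
levels, $\tilde F_\eps$ is admissible after a rotation of $\R^{N-1}$.}

\begin{proof}
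We keep the old singular sets. For each square $\zeta_j$, with vertices
$p+\ell\Z$, we add the set $\{\phi_j^0\in p+\ell\Z\}$. For each level $p$ of
direction $i$, belonging to a node with function $\omega$, we add the single
set
\[
  \{t_i^0+\omega^0=p\}\cup\{t_i^0-\omega^0=p\}.
\]
The function $\omega^0$ depends only on the squares and on the levels of
directions less than $i$. It has finitely many smooth branches, since it is
obtained from $F_0$ by piecewise affine operations. So we may choose first
the squares, and then the moved levels in order of increasing direction. By
Section~\ref{sec:genpos}, generic choices keep all the sets in general
position.

Condition (A1) is Claim~2. The map $\tilde F_0$ has finitely many smooth
branches. For $\eps=0$, the sum of the two coordinates of $\gamma_i(y)$ is
$y$ plus a constant, so the sum of the two coordinates of $E^{(i)}$ is
$t_i^0$ plus a constant. Thus (A2) holds after a rotation.

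To check (A3) at a point $x$, we go through the squares and switches in the
above order. Suppose that $x$ is not in the singular set of one of them. On a
fixed neighborhood of $x$ and for small $\eps$, the curve is then evaluated
only on straight parts. So the differentials of the outputs are linear
combinations of those of the inputs, with constant coefficients independent
of $\eps$. If $x$ is in the singular set, we adjoin the differentials of the
outputs, of which there are at most four, to the list of one-forms. Outside
the slabs $\gamma_i$ is straight, and the final addition to $F'$ is a fixed
linear map. This proves (A3), and with it Proposition~\ref{prop:step}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:compress}}

Adding zero components, we may assume $N\ge N_*$. By Whitney's projection
argument, after a rotation the first $m$ components $s$ of $\Psi$ form an
embedding. Let $0<\eta<1$. We set $\eta s$ aside and replace $s$ in $\Psi$ by
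$\sqrt{1-\eta^2}\,s$, which does not change the local rank.

The constant family given by this new map, with no singular sets, is
admissible. Applying Proposition~\ref{prop:step} finitely many times, we get
an admissible family $F_\eps$ in $\R^{N_*}$. For small $\eps>0$, the map
$(\eta s,F_\eps)$ is an embedding which induces the original metric. Its
target has dimension $m+N_*=d+20n+10$. \qed

\begin{remark}\label{rem:small}
 Since $\eta$ is arbitrary, $2n+1$ components of the resulting embedding form
 by themselves an embedding whose image is as small as we wish.
\end{remark}

\section{A Function Space Associated with a Space Form}\label{sec:space}

From now on, $(M,g)$ has constant curvature $c$. The metric $\sigma^2g$ is a
quadratic expression in the linear functions. These functions are only
locally defined, however, and the expression is indefinite. In this section,
we replace them by global functions, and we choose $\sigma$ so that the
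expression becomes positive near each point, up to relations.

\begin{proposition}\label{prop:space}
 There are a function $\sigma\ge1$, a function space $\A\ni\sigma$, and an
 element $G\in S^2\A$ with the following properties.
 \begin{enumerate}[({B}1)]
 \item $\A$ has local rank at most $9n+2$, a basis of $\A$ embeds $M$, and
   each $\A_x$ contains the germs of all linear functions.
 \item $G$ induces $\sigma^2g$.
 \item For each $x$, the image of $G$ in $S^2\A_x$ is equivalent to a
   positive element.
 \end{enumerate}
\end{proposition}

Let $Z$ be a section of $\E$ with coordinates $Z^i$ in a parallel orthonormal
frame with signs $\epsilon_i$. We put $Q(Z)=\sum\epsilon_i[Z^i]^2$. This does
not depend on the frame, and $Q(Y)$ induces $\sigma^2g$.

\subsection{The conformal factor}\label{sec:factor}

Put $K=|c|+2$, and fix a small $\rho$ such that $\nu_q\le1/(2K+2)$ on
$B(q,2\rho)$. Let $0<\eta<1$, and apply Lemma~\ref{lem:balls} to the constant
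$K$. We get balls $B_q=\{\nu_q<a_q\}$ of radii close to $\rho$, whose spheres
we may take in general position, and weights $0<\kappa_q<\eta$. Take $\eps$
so small that no point lies in $n+1$ shells, and that the conclusion of the
lemma holds for all $\beta_q$ which agree with the indicator function of
$B_q$ outside its shell. With the corner $(u,r)$, we define $\sigma$ by
\begin{equation}\label{eq:sigma}
  \sigma-\sum_q\kappa_q\,r\bigl(\sigma(a_q-\nu_q)\bigr)=1 .
\end{equation}
At each point, the sum of $\kappa_qa_q$ over the balls containing it is at
most $1/2$. So the left side vanishes at $\sigma=0$, and its
$\sigma$-derivative lies in $[1/2,1]$ for $\sigma\ge0$. Hence
\eqref{eq:sigma} has a unique positive solution, which is smooth and
satisfies $1\le\sigma\le2$. We define $b_q$ by \eqref{eq:ball}, and put
$u_q=u(b_q)$ and $r_q=r(b_q)$.

\begin{lemma}\label{lem:timelike}
 If $\eta$ is small enough, the following holds at every $x\in M$. There is a
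 sum $\hat Q$ of the squares of a spanning set of linear functions such that
 \[
   Q(Y)+2n\sum_{q\in I_1}\kappa_q^2\bigl([u_q]^2+[r_q]^2-[b_q]^2\bigr)
   \ \ge\ \tfrac12\hat Q
 \]
 as germs at $x$, where $I_1$ is the set of balls whose shells contain $x$.
\end{lemma}

\begin{proof}
Let $I_0$ be the set of balls with $b_q(x)>\eps$. For $q\in I_0$, we have
$r_q=b_q$ near $x$, modulo constants. So \eqref{eq:sigma} gives, near $x$ and
modulo constants,
\begin{equation}\label{eq:T}
  -\inner YT=\sum_{q\in I_1}\kappa_qr_q,
\end{equation}
where
\[
  T=\lambda P+\sum_{q\in I_0}\kappa_qX_q,\qquad
  \lambda=1-\sum_{q\in I_0}\kappa_qa_q\in[\tfrac12,1].
\]
Since $K-1\le\sum_{I_0}\kappa_q\le K+1$, we have
\[
  \inner TT\le-c\lambda^2-2\lambda\sum_{q\in I_0}\kappa_q\le|c|-(K-1)=-1 .
\]

Take a parallel orthonormal frame whose timelike vector is proportional to
$T$. Let $\tau$ be the timelike coordinate of $Y$, and let $\hat Q$ be the
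sum of the squares of all coordinates of $Y$. Then
$Q(Y)=\hat Q-2[\tau]^2$. By \eqref{eq:T}, the inequality $|I_1|\le n$, and
the Cauchy--Schwarz inequality,
\[
  [\tau]^2\le n\sum_{q\in I_1}\kappa_q^2[r_q]^2 .
\]
The vectors $T$ lie in a compact set of timelike vectors of $\E$, and the
vectors $a_qP-X_q$ lie in a compact subset of $\E$. These sets depend only on
$M$ and $\rho$. Hence $[b_q]^2\le C\hat Q$, with $C$ independent of $x$ and
$\eta$. The left side in the statement is therefore at least
$(1-2n^2\eta^2C)\hat Q$, and it suffices to take $4n^2\eta^2C\le1$.
\end{proof}

We fix such an $\eta$, and with it $\sigma$ and $Y$.

\subsection{Proof of Proposition \ref{prop:space}}

We need two further finite families of balls.

The defining functions of the balls containing a given point span the linear
functions there. By compactness, there is a finite family in which every
point lies in several balls whose defining functions span. We call these the
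{\it spanning balls}.

Next, cover $M$ by finitely many balls $D_\alpha$. For each $\alpha$, choose
$n+2$ slightly larger concentric balls and a parallel orthonormal frame near
them, and pair each of these balls with one vector of the frame. We number
all these {\it cutting balls\/} $j=1,\dots,L$, those with the same $\alpha$
being consecutive.

We put the spheres of these two families in general position. For them we use
a corner $(u,r)$ with a new $\eps\le1$, so small that:
\begin{itemize}
\item no point lies in $n+1$ of their shells;
\item the spanning property persists for the sets $\{b>\eps\}$;
\item $D_\alpha$ is disjoint from the shells of its own cutting balls.
\end{itemize}

\subsubsection*{Cutting up the section $Y$}
We define sections $Z_0=Y,Z_1,\dots,Z_L$ of $\E$ inductively. Let $b$ be the
defining function of the $j$-th cutting ball. Let $\phi$ be the coordinate of
$Z_{j-1}$ along the associated frame vector, and $\epsilon(j)$ the sign of
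that vector. Choose $\lambda$ with $|\phi|\le\lambda$ near the closed ball,
and put
\[
  t=\Lambda\,r(b)-\lambda-1,\qquad\text{where }\Lambda\,r(\eps)>2\lambda+2 .
\]
Form the switch $(E,O)$ of $(t,\phi)$ along the corner. Outside the ball,
$O=(\phi,0)$ and $E$ is constant. Inside the ball and off its shell,
$O=(0,\phi)$. Hence
\begin{equation}\label{eq:global}
  t,\quad E_1,\quad E_2,\quad O_1-\phi,\quad O_2
\end{equation}
extend by constants to functions on all of $M$. We obtain $Z_j$ from
$Z_{j-1}$ by replacing the coordinate $\phi$ by $O_1$, and we put
\[
  G_j=\epsilon(j)\bigl([E_1]^2+[E_2]^2+[O_2]^2-[t]^2\bigr),\qquad
  G=\sum_jG_j .
\]
The $n+2$ consecutive steps belonging to $D_\alpha$ annihilate all
coordinates on $D_\alpha$. Later steps do not change the section where it
vanishes, since $|O|\le|\phi|$. Thus $Z_L=0$.

Let $\A$ be spanned by the functions \eqref{eq:global} for all $j$, together
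with $r(b)$ and $u(b)-b$ for the balls of all three families. It contains
$\sigma$ by \eqref{eq:sigma}.

\claim1{{\rm(B1)} holds.}

\begin{proof}
On $\{b>\eps\}$ the function $r(b)$ equals $b$ modulo constants. So the
spanning balls put all linear germs in $\A_x$, and a basis of $\A$ is an
immersion. Suppose that all functions of $\A$ agree at $x$ and $x'$. Since
$r$ is strictly increasing on $(0,\infty)$, the point $x'$ lies in the
spanning balls chosen for $x$, and their defining functions agree at $x$ and
$x'$. Thus $Y(x)=Y(x')$ in a local trivialization, and $x=x'$.

Off the shell of a ball, the functions attached to that ball are locally
affine combinations of $b$ and, for a cutting ball, of $\phi$. Moreover
$\phi$ is a combination of linear functions and of earlier functions
$O_1-\phi$. So $\A_x$ is spanned by the linear functions, by two functions
for each shell of Section~\ref{sec:factor} through $x$, and by at most six
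functions for each other shell through $x$. This gives
$\dim\A_x\le n+2+2n+6n$.
\end{proof}

\claim2{$G\sim Q(Y)$ in $S^2\A_x$ for every $x$. In particular, {\rm(B2)}
holds.}

\begin{proof}
If $x$ is outside the $j$-th closed ball, then $G_j=0$ and $Z_j=Z_{j-1}$ near
$x$. Otherwise the germs of $E$, $O$, $t$ and $\phi$ lie in $\A_x$, and
$E\pm O$ is a bend of $t\pm\phi$. Adding these two relations gives
\[
  [E_1]^2+[E_2]^2+[O_1]^2+[O_2]^2\sim[t]^2+[\phi]^2 .
\]
Hence
$Q(Z_{j-1})-Q(Z_j)=\epsilon(j)([\phi]^2-[O_1]^2)\sim G_j$.
Now sum over $j$ and use $Z_L=0$.
\end{proof}

\claim3{{\rm(B3)} holds.}

\begin{proof}
By Claim~2 and Lemma~\ref{lem:timelike}, $G$ is equivalent at $x$ to
$\frac12\hat Q$ plus a sum of squares. The element $\hat Q$ is positive for
the space of linear germs. The space $\A_x$ is obtained from that space by
successively adjoining bends, namely $(u(b),r(b))$ and $E\pm O$. By
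Lemma~\ref{lem:bend}, $\hat Q$ is equivalent to a positive element of
$S^2\A_x$.
\end{proof}

\section{Positive Weights and the Main Theorem}\label{sec:signs}

In this section, we turn the local positivity (B3) into an embedding of small
local rank, and then prove Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:positive}
 For some $\eta>0$, the metric $\sigma^2g-\eta\,d\sigma^2$ is induced by an
 embedding of $M$ into a Euclidean space with local rank at most $63n+2$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:positive}}

We first pass from one locally positive expression to the next by many small
steps, each of which changes at most four weights.

\claim1{There are $H>0$ in $S^2\A$, inducing a tensor $h$, finitely many
$\psi_a\in\A$, and positive functions $w_a$, such that
\begin{equation}\label{eq:weights}
  \sigma^2g=h+\sum_aw_a\,d\psi_a^2,\qquad
  w_a=\text{\rm constant}+\sum_j\lambda_{aj}\beta_j .
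\end{equation}
Here each $\beta_j$ is a function of the defining function $b_j$ of a ball,
and is constant outside the middle third of the shell
$\{0\le b_j\le\eps\}$ on either side. No point lies in $n+1$ of these shells,
and for each $j$ at most four of the constants $\lambda_{aj}$ are nonzero.
The balls may be taken arbitrarily small.}

\begin{proof}
Let $w^G$ be a weight system representing $G$. Let $w^H$ be a nonnegative one
representing some $H_0>0$ in $S^2\A$. By (B3) and Lemma~\ref{lem:relations},
each point has a neighborhood on which $w^G-\eta w^H$ differs from a
nonnegative weight system by a sum of relations, for some $\eta>0$. The same
then holds on that neighborhood for all smaller $\eta$. By compactness, there
are one $\eta>0$, a finite open cover $\{U_\alpha\}$, and nonnegative weight
systems $w^\alpha$ such that
\[
  w^\alpha=w^0+\sum_kR_{\alpha k},\qquad w^0=w^G-\eta w^H,
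\]
where each $R_{\alpha k}$ is a relation on $U_\alpha$. Let $\psi_a$ be all
the functions occurring in these finitely many systems and relations. Choose
$\mu>0$ with
\[
  H=\eta H_0-\mu\sum_a[\psi_a]^2>0 .
\]
For a partition of unity $\{\chi_\alpha\}$ subordinate to $\{U_\alpha\}$, we
have
\[
  w^0+\sum_{\alpha,k}\chi_\alpha R_{\alpha k}
  =\sum_\alpha\chi_\alpha w^\alpha\ge0 .
\]

Separately for each pair $(\alpha,k)$, replace $\chi_\alpha$ on the left side
by an approximation $\sum\kappa_j\beta_j$ from Lemma~\ref{lem:balls}, using
balls whose closures lie in $U_\alpha$. We put the spheres of all these balls
in general position, take the shells thin, and let $\beta_j$ rise from $0$ to
$1$ in the middle third of its shell. If the approximations are good enough,
all entries of the resulting variable weight system exceed $-\mu$. It induces
the same tensor as $w^0$, because each $\beta_j$ multiplies a relation which
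holds on its support. Adding $\mu$ to the entry of every $\psi_a$, we obtain
\eqref{eq:weights}.
\end{proof}

By (B1) and compactness, we may assume that each $b_j$ agrees near its closed
ball with some $y_j\in\A$, modulo constants. We call an index $a$ {\it
active\/} at $x$ if $x$ lies in the $j$-th shell for some $j$ with
$\lambda_{aj}\ne0$. At most $4n$ indices are active at any point.

\claim2{There are functions $t_a\ge0$, a function space $\A'\supset\A$ of
local rank at most $21n+2$ containing all $t_a$ and $\sqrt{w_a}$, and $H'>0$
in $S^2\A'$ inducing $h$. Moreover, $t_a\ge2$ on the support of $dw_a$, and
$t_a$ vanishes near every point at which $a$ is not active.}

\begin{proof}
Let $\hat\beta_j\ge0$ be a function of $b_j$ which is supported in the shell
and equals $2$ on its closed middle third. Put
$t_a=\sum_{\lambda_{aj}\ne0}\hat\beta_j$.

Applying \eqref{eq:bend} near the ball, we get a bend of $y_j$ on all of $M$.
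Its first component is a small multiple of $\beta_j$. Its second component
differs from $y_j$ by a function of $b_j$ which is zero outside the ball and
locally constant off the shell. We do the same for $\hat\beta_j$, and adjoin
all these bends to $\A$. This raises the local rank by at most $4n$, and the
new space contains $t_a$ and $w_a$.

Then we adjoin, for each $a$, the bend \eqref{eq:bend} of $w_a$ with $f$ the
square root. It is constant near the points at which $a$ is not active, so
the local rank rises by at most $8n$. Repeated use of Lemma~\ref{lem:bend}
gives $H'$.
\end{proof}

We fix a new $\eta>0$ so small that
\begin{equation}\label{eq:slack}
  H'-\eta[\sigma]^2-2\eta^2\sum_a\bigl([t_a]^2+[\sqrt{w_a}\,]^2\bigr)>0 .
\end{equation}
This element is the sum of the squares of a basis of $\A'$. Let $F_0$ be the
map formed by that basis. It is an embedding by (B1).

For each $a$, choose a square $\zeta_a$ with vertices $p_a+\ell\Z$, where the
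mesh satisfies $\ell\sqrt{w_a}\le\eta/4$ on $M$. We choose the $p_a$ so that
the sets $\{\psi_a\in p_a+\ell\Z\}$ are in general position. We then round
the squares so finely that, at each point, at most $n$ of the maps
$\zeta_a(\psi_a)$ fail to be locally affine in $\psi_a$.

\claim3{Let $\phi$ be one of the two components of $\zeta_a(\psi_a)$. There
is a map $\Theta:M\to\R^5$ inducing
\[
  w_a\,d\phi^2+\eta^2\bigl(dt_a^2+(d\sqrt{w_a})^2\bigr)
\]
which is an affine function of $\phi$ near every point at which $a$ is not
active.}

\begin{proof}
We drop the index $a$. Let $(E,O)$ be the switch of
$(\eta(t-1),\sqrt w\,\phi)$ along a corner with $\eps\le\eta/4$, and put
\[
  \Theta=\Bigl(E,\ O_1,\
    \eta\sqrt w\,\exp\frac{\sqrt{-1}\,O_2}{\eta\sqrt w}\Bigr)
  \in\R^2\times\R\times\C .
\]
On $\{t<2\}$ the function $w$ is locally constant. So there $\Theta$ induces
$|dE|^2+|dO|^2=\eta^2dt^2+w\,d\phi^2$, as required. On $\{t>3/2\}$,
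Lemma~\ref{lem:switch} gives $|dE|^2=\eta^2dt^2$ and
$O=(0,\sqrt w\,\phi)$. There the last entry of $\Theta$ is
$\eta\sqrt w\exp(\sqrt{-1}\,\phi/\eta)$, which induces
$w\,d\phi^2+\eta^2(d\sqrt w)^2$. These two open sets cover $M$.

Near a point at which $a$ is not active, $t=0$ and $w$ is constant. Then
$O=(\sqrt w\,\phi,0)$, and all entries of $\Theta$ other than $O_1$ are
constant.
\end{proof}

Let $\Psi$ consist of $F_0$ and of the two maps $\Theta$ for every $a$. It is
an embedding. The squares of the differentials of the two components of
$\zeta_a(\psi_a)$ add up to $d\psi_a^2$. So by \eqref{eq:weights},
\eqref{eq:slack} and Claim~3, $\Psi$ induces
\[
  h-\eta\,d\sigma^2+\sum_aw_a\,d\psi_a^2=\sigma^2g-\eta\,d\sigma^2 .
\]
Near a point $x$, the components of $\Psi$ are affine combinations of the
following functions:
\begin{itemize}
\item the functions of $\A'$;
\item the two components of each of at most $n$ maps $\zeta_a(\psi_a)$;
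\item the ten components of the maps $\Theta$ for each of at most $4n$ active
  indices.
\end{itemize}
Hence the local rank is at most $(21n+2)+2n+40n=63n+2$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $\eta$ and $\Psi$ be as in Proposition~\ref{prop:positive}. For small
$\delta>0$, there is a smooth function $k$ on $[1,\infty)$ with
\[
  k'(\sigma)^2=\eta-\frac{\delta^2}{\sigma^2-\tilde c\,\delta^2}>0 .
\]
The embedding $(\Psi,k(\sigma))$ has local rank at most $63n+3$ and induces
\[
  g'=\sigma^2g-\frac{\delta^2\,d\sigma^2}{\sigma^2-\tilde c\,\delta^2}.
\]
By Theorem~\ref{thm:compress}, $g'$ is induced by an embedding $F:M\to\R^D$
with $D=83n+13$. Define a map into the unit sphere $S^{2D-1}\subset\C^D$ by
\[
  f=\frac1{\sqrt D}
  \Bigl(\exp\frac{\sqrt{-D}\,F_1}{\delta},\dots,
        \exp\frac{\sqrt{-D}\,F_D}{\delta}\Bigr).
\]
It induces $g'/\delta^2$. By Remark~\ref{rem:small}, we may assume that
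$2n+1$ components of $F$ form an embedding and have oscillation less than
$2\pi\delta/\sqrt D$. Then $f$ is an embedding.

Around any point of $\Sigma^{2D}(\tilde c)$ there are polar coordinates
$(R,\vartheta)$, with $\vartheta\in S^{2D-1}$, in which the metric is
$dR^2/(1-\tilde cR^2)+R^2\,|d\vartheta|^2$. The map
$(R,\vartheta)=(\delta/\sigma,f)$ is an embedding of $M$ into
$\{R\le\delta\}$, and it induces
\[
  \frac{\delta^2\,d\sigma^2}{\sigma^2(\sigma^2-\tilde c\,\delta^2)}
  +\frac{g'}{\sigma^2}=g .
\]
Finally, $\delta$ is arbitrarily small, $2D=166n+26\le200n$, and
$\Sigma^{2D}(\tilde c)$ passes through any given point of
$\Sigma^{200n}(\tilde c)$ as a totally geodesic submanifold. \qed

\begin{remark}
 We have made no attempt to optimize the constant. The dimension $166n+26$
 obtained above is smaller than G\"unther's general bound $n(n+5)/2$
 \cite{Gunther} only for $n\ge328$. We do not know whether the lower bound
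 $2n$ in \eqref{eq:lower} is attained by all closed hyperbolic
 $n$-manifolds. The construction uses cutoffs in an essential way, and it
 gives no information about real-analytic embeddings.
\end{remark}

\end{document}
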